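\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[On eigenvalues of the $P(\phi)_2$ Hamiltonian]{On eigenvalues of the
$\phi^4_2$ and $P(\phi)_2$ Hamiltonians with complex couplings}
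\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bender and Wu studied the quartic oscillator as a model of a field theory, and
found that its levels of a given parity are analytic continuations of one
another. We prove that this is true in the field theory itself. For the
$\phi^4$ Hamiltonian on a circle, with no ultraviolet cutoff, all levels with
the same momentum and parities are branches of one analytic function of the
mass and the coupling constant. The same holds for polynomial interactions of
any even degree $d\ge4$.

As a consequence, for almost all real couplings the only degeneracy in the
$\phi^4$ spectrum is the one between a moving state and its mirror image.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the analytic continuation of energy levels in the quantum
theory of a scalar field $\phi$ on the circle $\R/2\pi\Z$, with a polynomial
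self-interaction $P(\phi)$. We write $\int$ for the mean value over the circle
and split the field as $\phi=q+\xi$, where $q=\int\phi$ and
\[
\xi(x)=\sum_{k\ne0}(2|k|)^{-1/2}\bigl(\alpha_ke^{ikx}+\alpha_k^*e^{-ikx}\bigr).
\]
The $\alpha_k$ are the annihilation operators of a Fock space $\cF'$. The
Hamiltonian acts in $\cF=L^2(\R,dq)\otimes\cF'$ by
\begin{equation}\label{eq:H}
H(P)=-\tfrac12\partial_q^2+H'+\int\wick{P(q+\xi)},\qquad
H'=\sum_{k\neq0}|k|\,\alpha_k^*\alpha_k ,
\end{equation}
where the colons denote Wick ordering in $\xi$. This is the usual $P(\phi)_2$
Hamiltonian. Another choice of the length of the circle, or of the mass in the
free part and in the Wick ordering, only rescales the energy and changes the
coefficients of $P$ affinely. If $\xi$ is dropped, \eqref{eq:H} becomes a
Schr\"odinger operator with a polynomial potential.

For even $d$, let $\cP_d$ be the set of complex polynomials of degree $d$ whose
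leading coefficient has positive real part, and let $\cP_d^{\rm ev}$ consist of
the even ones. For $P\in\cP_d$ the spectrum of $H(P)$ is discrete.

The operator $H(P)$ commutes with the momentum $\sum k\alpha_k^*\alpha_k$ and
with the reflection $R\colon\phi(x)\mapsto\phi(-x)$. A \emph{sector} is either
the subspace of a given momentum $p\ne0$, or one of the two subspaces with
$p=0$ and $R=\pm1$. If $P$ is even, $H(P)$ also commutes with
$J\colon\phi\mapsto-\phi$, and each sector splits into the two
\emph{half-sectors} $J=\pm1$. The \emph{spectral locus} of a sector or
half-sector is the set of pairs $(P,E)$ such that $E$ is an eigenvalue of
$H(P)$ in that subspace. An eigenvalue is \emph{simple} if its algebraic
multiplicity in that subspace is one.

We prove the following three theorems.

\begin{theorem}\label{thm:one}
In every half-sector, the spectral locus of $H(g\phi^4+a\phi^2)$ over
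$\{a\in\C,\ \re g>0\}$ is irreducible, and its generic point is a simple
eigenvalue. Hence any two levels of a half-sector are analytic continuations of
each other in $(a,g)$.
\end{theorem}

For example, a germ of the vacuum energy determines every excited level that
has the quantum numbers of the vacuum.

\begin{theorem}\label{thm:two}
For almost all $a\in\R$ and $g>0$, each eigenspace of $H(g\phi^4+a\phi^2)$ in
$\cF$ is spanned either by one state of momentum zero, or by a state of
momentum $p\neq0$ and its mirror image.
\end{theorem}

\begin{theorem}\label{thm:three}
Let $d\ge4$ be even. The spectral locus of every half-sector over
$\cP_d^{\rm ev}$ is irreducible, and so is the spectral locus of every sector
over $\cP_d$. In both cases the generic point is a simple eigenvalue.
\end{theorem}

The proof starts from the limit of a deep double well, where eigenvalues are
labelled by Fock states. The sum of the nearby eigenvalues on one component of
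the spectral locus is holomorphic. Therefore the poles which perturbation
theory produces at resonances must cancel within each component. Near a
threshold of particle production the residues have a definite sign, and this
forces states with different numbers of particles onto the same component.
A separate argument, by complex scaling of $q$, shows that every component
reaches the double-well limit.

\subsection{Some previous results}
Bender and Wu \cite{BW1,BW2} discovered the phenomenon for the quartic
oscillator, which is $\phi^4$ theory with no space dimension. Simon \cite{Si70}
began its rigorous study. Eremenko and Gabrielov \cite{EG} proved that the
spectral locus of the even quartic oscillator has exactly two components, and
we use their theorem. Alexandersson and Gabrielov \cite{AG} proved
irreducibility for all polynomial potentials of a given degree, and
Alexandersson \cite{Al} treated the even ones. Theorem~\ref{thm:three} is the
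counterpart of these two results in field theory. The proofs in \cite{EG,AG,Al}
rest on Nevanlinna's theory of second order ordinary differential equations,
which does not apply to \eqref{eq:H}.

In field theory, Dorey and Tateo \cite{DT} used analytic continuation, supported
by numerics, to pass from the ground state of an integrable model to its
excited states. The $\phi^4$ model is not believed to be integrable, and its
levels of equal symmetry are expected not to cross; see Rychkov and Vitale
\cite{RV1} for numerical evidence. We know of no earlier proof of
irreducibility, or of generic simplicity of the whole spectrum, for this model.

Several of our tools are borrowed. The separate treatment of $q$ is used in the
numerical papers \cite{RV2,BL}, and complex scaling goes back to \cite{AC}.
Aida \cite{Ai} studied the semiclassical limit of the lowest eigenvalues of
$P(\phi)_2$ Hamiltonians. The vanishing of certain amplitudes at threshold,
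which we have to circumvent, was found by Voloshin and Smith \cite{Vo,Sm}. The
computations in the Appendix use the methods of \cite{BG,Br,Vo,Do}.

\begin{remark}
For the oscillator, scaling reduces $(a,g)$ to one parameter. On a circle of
fixed length it does not, and our proof varies both. We make no claim about
irreducibility for a fixed value of $g$.
\end{remark}

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants which may change from line to
line. Operator inequalities are meant in the sense of quadratic forms.

\subsection{The Hamiltonian}
Let $\cD$ be the span of the products of a Schwartz function of $q$ and a Fock
basis vector of $\cF'$. A subscript $\Lambda$ on a field means that only the
modes $|k|\le\Lambda$ are kept. The following facts are standard.

\begin{lemma}[see \cite{GJ,SHK,Si74}]\label{lem:standard}\
\begin{enumerate}[(I)]
\item For real $P\in\cP_d$, the operator $H(P)$ is essentially self-adjoint on
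$\cD$, is bounded below, and has compact resolvent.

\item Let $m>0$ and $\omega_k=\sqrt{m^2+k^2}$. Then $\cF$ is the Fock space of
operators $a_k$, $k\in\Z$, obtained by a Bogoliubov transformation, with
$\phi=\sum_k(2\omega_k)^{-1/2}(a_ke^{ikx}+a_k^*e^{-ikx})$ and
$H(\frac12m^2\phi^2)=H_m+e(m)$, where
\[
H_m=\sum_k\omega_ka_k^*a_k,\qquad
e(m)=\frac m2+\frac12\sum_{k\ne0}\Bigl(\omega_k-|k|-\frac{m^2}{2|k|}\Bigr).
\]
Put $N=\sum a_k^*a_k$. The domains $D(H_m)$ and $\cH_j=D(N^j)$ do not depend
on $m$.

\item The operator $\int\wick{\phi^r}$ is bounded from $\cH_{j+r/2}$ to $\cH_j$,
and is the norm limit of $\int\wick{\phi_\Lambda^r}$.

\item Realize $\cF'$ as $L^2$ of a Gaussian measure. Then the variance of
$\xi_\Lambda(x)$ is $O(1+\log\Lambda)$, and
$\|\int\wick{\xi^r}-\int\wick{\xi_\Lambda^r}\|_2=O(\Lambda^{-1/4})$.

\item \emph{(Nelson's bound.)} Let $V$ and $V_\Lambda$, $\Lambda\ge1$, be real
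elements of the Wiener chaos of order at most $4$, with
$V_\Lambda\ge-A(1+\log\Lambda)^2$ and $\|V-V_\Lambda\|_2\le A\Lambda^{-1/4}$.
Then $H'+V\ge-C$, where $C$ depends only on $A$.
\end{enumerate}
\end{lemma}

The uniformity in (V) is part of the usual proof: hypercontractivity bounds the
expectation $\mathbf E e^{-2V}$ in terms of $A$, and
$H'+V\ge-\frac12\log\mathbf Ee^{-2V}$.

Let $P\in\cP_d$ and $Q$ be real, with $\deg Q\le d$. Applying (I) to $P\pm tQ$,
we see that $\int\wick{Q}$ is form bounded relative to $H(P)$, with relative
bound zero if $\deg Q<d$. Hence the closures of the forms $H(P)$, $P\in\cP_d$,
define a holomorphic family of type (B) with compact resolvent
\cite[VII.4]{Ka}. If $d=4$, their operator domains contain $\cH_2\cap D(H_m)$.

\begin{lemma}\label{lem:norm}
Let $P\in\cP_{d'}$ with $2\le d'<d$. As $t\downarrow0$, $H(P+t\phi^d)$ tends to
$H(P)$ in the norm resolvent sense, locally uniformly in $P$.
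\end{lemma}

\begin{proof}
By (I), $\int\wick{\phi^d}\ge-\re H(P)-C$. So for large $M$ the operators
$R_t=(H(P+t\phi^d)+M)^{-1}$, $0\le t\le\frac12$, are uniformly bounded from
$\cF$ to the form domain of $H(P)$, which is compactly embedded in $\cF$. Let
$f_t\to f$ weakly along a sequence $t\to0$. Testing against $\cD$ shows that
every limit point of $R_tf_t$ equals $R_0f$. This gives $\|R_t-R_0\|\to0$. The
argument also allows $P$ to run through a convergent sequence.
\end{proof}

\subsection{Components of the spectral locus}
Fix a sector or a half-sector. If the boundary of a bounded open set
$G\subset\C$ is free of spectrum at $P_0$, then for $P$ near $P_0$ the
eigenvalues in $G$ are those of a finite matrix holomorphic in $P$. So the
spectral locus is an analytic hypersurface. For an irreducible component $\cC$
put $\cC(P)=\{E:(P,E)\in\cC\}$. Adding the same constant to $P$ and $E$
preserves every component, so the constant term of $P$ plays no role.

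\begin{lemma}\label{lem:comp}
Let $\cC$ be a component of a spectral locus over $\cP_d$ or $\cP_d^{\rm ev}$.
\begin{enumerate}[(a)]
\item For $G$ as above and $P$ near $P_0$, the set $\cC(P)\cap G$ is the zero
set of a monic polynomial with holomorphic coefficients, which divides the
characteristic polynomial. In particular, the property
$\cC(P)\cap G\ne\emptyset$ persists when $P$ and $G$ vary continuously and
$\partial G$ stays free of spectrum.
\item A connected set of simple eigenvalues lies on one component and meets no
other.
\item $\cC(P)\ne\emptyset$ for every real $P$.
\item Let $P=0$, or let $P\in\cP_{d'}$ be real with $d'<d$ (and even in the even
case). Then $\cC(P+t\phi^d)$ contains a point which stays bounded as
$t\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), take the reduced Weierstrass polynomial of $\cC$. Statement (b) holds
because a simple eigenvalue is a smooth point of the locus.

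Put $u(P)=-\min\{\re E:E\in\cC(P)\}$, with $u=-\infty$ if $\cC(P)$ is empty. The
part of the spectrum in $\re E\le M$ is locally uniformly bounded. So by (a),
$\max(u,-M)$ is plurisubharmonic for every $M$, and hence so is $u$. The real
polynomials do not form a pluripolar set. Therefore $\cC(P_0)\neq\emptyset$ for
some real $P_0$.

Along a segment of real polynomials the eigenvalues are given by real analytic
functions defined on the whole segment \cite[VII.3.5, VII.4.8]{Ka}. For a segment
starting at $P_0$, by (a) one of these functions lies on $\cC$ at infinitely
many points near $P_0$, and then it lies on $\cC$ throughout. This proves (c).

For (d), take such a function $E(t)$ for $P_t=P+t\phi^d$, $0<t<1$. The
Hellmann--Feynman formula gives $(1-t)E'=\langle H(P_1)\rangle-E\ge-C-E$. So
$(E+C)/(1-t)$ is nondecreasing, and $E$ is bounded above as $t\downarrow0$. It is
bounded below since $H(P_t)=(1-t)H(P)+tH(P_1)$.
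\end{proof}

\subsection{A uniform lower bound}
Put $\Xi_r=\int\wick{\xi^r}$ and $W(\phi)=g(\phi^2-w)^2$. Since $\int\xi=0$,
\begin{equation}\label{eq:terms}
H(W)=-\tfrac12\partial_q^2+H'+W(q)+6gq^2\Xi_2-2gw\Xi_2+4gq\Xi_3+g\Xi_4 .
\end{equation}
Denote the seven terms by $T_1,\dots,T_7$.

\begin{lemma}\label{lem:stable}
For each $A>0$ there is $C$ such that $\pm T_i\le C(H(W)+C)$ for all $i$,
whenever $0<g\le1$, $w\ge0$ and $gw\le A$.
\end{lemma}

\begin{proof}
We first show that for a real number $q$ and a real function $\xi$ of mean zero,
with $\phi=q+\xi$,
\begin{equation}\label{eq:classical}
W(q)+g(q^2+w)\int\xi^2+g\int\xi^4\le C\int\bigl(W(\phi)+\xi^2\bigr).
\end{equation}
If $\int\phi^4\ge4w^2$, then $\int W(\phi)\ge\frac g4\int\phi^4$, and the left
side is at most $Cg\int\phi^4$. Otherwise $q^2$ and $\int\xi^2$ are at most
$2w$, so the middle term is at most $3A\int\xi^2$. The identity
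$q^2-w=\int(\phi^2-w)-\int\xi^2$ gives $W(q)\le2\int W(\phi)+4A\int\xi^2$. The
identity $\xi^2=(\phi^2-w)-(q^2-w)-2q\xi$ gives
$g\xi^4\le3W(\phi)+3W(q)+12gq^2\xi^2$. This proves \eqref{eq:classical}.

It suffices to find $\delta>0$ such that $\sum(1+\delta_i)T_i\ge-C$ whenever all
$|\delta_i|\le\delta$. Choose $\kappa>0$ with $\kappa\Xi_2\le\frac14H'+1$. Fix
$q$ and put $V=\sum_{i\ge3}(1+\delta_i)T_i+\kappa\Xi_2$. Let $V_\Lambda$ be the
same expression with $\xi_\Lambda$ in place of $\xi$. For small $\delta$, by
\eqref{eq:classical} and $|q\xi^3|\le q^2\xi^2+\xi^4$, the expression
$V_\Lambda$ without Wick ordering is at least $3c\,(W(q)+g\int\xi_\Lambda^4)$.
With $\ell=1+\log\Lambda$, Wick ordering changes it by at most
$C\ell(1+gq^2+g\int\xi_\Lambda^2)+C\ell^2$. Since $gq^2\le A+W(q)^{1/2}$, we get
\[
V_\Lambda\ge cW(q)-C\ell^2,\qquad
\|V-V_\Lambda\|_2\le CM\Lambda^{-1/4},\qquad M=1+W(q).
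\]
Apply Nelson's bound to $4(V-cW(q)+C'\log^2M)$, with $C'$ large and with
$V_{M^4\Lambda}$ as the approximation to $V$. It gives
$\frac14H'+V\ge cW(q)-C'\log^2M-C$, which is bounded below uniformly in $q$.
The remaining terms add up to at least $(\frac12-\delta)H'-1$.
\end{proof}

\section{Labels}\label{sec:labels}

In Sections \ref{sec:labels} and \ref{sec:moves} we fix a half-sector, of
momentum $p$, and study its spectral locus over $\cP_4^{\rm ev}$.

\subsection{Definitions}
For $\eps>0$ and $m$ near the positive axis, consider the double well
\[
P_{m,\eps}=\tfrac18m^2\eps^2(\phi^2-\eps^{-2})^2-e(m).
\]
The translation $q\mapsto q+1/\eps$ preserves sectors and turns
$H(P_{m,\eps})$ into
\begin{equation}\label{eq:K}
K=H_m+\eps V_1+\eps^2V_2,\qquad
V_1=\frac{m^2}2\int\wick{\phi^3},\quad V_2=\frac{m^2}8\int\wick{\phi^4}.
\end{equation}

Let $n$ be a finite multiset of integers, the \emph{momenta} of its
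\emph{particles}. We write $n_k$ for the multiplicity of $k$, and
$|n|=\sum n_k$. The normalized Fock state $|n\rangle$, a positive multiple of
$\prod(a_k^*)^{n_k}|\emptyset\rangle$, has \emph{energy}
$E_n(m)=\sum n_k\omega_k$. We have $R|n\rangle=|{-n}\rangle$, and
\begin{equation}\label{eq:slope}
\frac{|n|^2m}{E_n(m)}\le E_n'(m)=\sum_k\frac{n_km}{\omega_k}\le|n|
\qquad(n\neq\emptyset).
\end{equation}

A \emph{label} is a multiset with sum $p$. If $p=0$, we identify $n$ with $-n$.
In the \emph{antisymmetric} sector, $p=0$ and $R=-1$, we also discard the
multisets with $n=-n$. The labels index an orthonormal eigenbasis of $H_m$ in
the sector. It consists of the vectors $|n\rangle$ if $p\neq0$, and of the
normalized vectors $|n\rangle\pm|{-n}\rangle$ if $p=0$. The set of labels does
not depend on the value of $J$.

A \emph{block} is a maximal set of labels with the same function $E_n(m)$. The
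functions $\omega_k$, $k\ge0$, are linearly independent. So two labels are in
the same block exactly when their momenta have the same absolute values.

\subsection{The normal form}\label{sec:normal}
Fix $m_0>0$. Let $K^\Lambda$ be \eqref{eq:K} with $\phi_\Lambda$ in place of
$\phi$ in $V_1$ and $V_2$. Consider the normally ordered monomials in
$a_k,a_k^*$, $|k|\le\Lambda$, that conserve momentum. Call such a monomial
\emph{resonant} if it commutes with $H_m$ at $m=m_0$. The other monomials can be
removed order by order in the usual way, which gives an identity of formal
series
\begin{equation}\label{eq:normal}
e^{-S}K^\Lambda e^{S}=Z=H_m+\sum_{r\ge1}\eps^rZ_r,\qquad
S=\sum_{r\ge1}\eps^rS_r .
\end{equation}
Here $Z_r$ is a combination of resonant monomials and $S_r$ of non-resonant
ones. Their degrees are at most $r+2$ and have the parity of $r$, because a
commutator lowers the total degree by an even number, at least two. The
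coefficients are holomorphic near $m_0$. The $Z_r$ commute with $R$, and are
symmetric for real $m$.

The next lemma is proved in the Appendix. In each statement $\Lambda$ is large
compared with the momenta involved.

\begin{lemma}\label{lem:amplitudes}\
\begin{enumerate}[(a)]
\item $Z_1=0$, and $Z_2|n\rangle=\Delta_n^\Lambda(m)|n\rangle$, where
$\Delta_n^\Lambda$ does not depend on $m_0$. If $n$ and $n'$ are different
labels in one block, $\Delta^\Lambda_n-\Delta^\Lambda_{n'}$ is a nonzero
rational function of $m$, independent of $\Lambda$.

\item Let $B=Z_3(m_0)$, and let the multisets $n,n'$ have the same momentum and
the same energy at $m_0$. If one of them arises from the other by replacing
three momenta, not all equal, by two, then $\langle n'|B|n\rangle$ is positive
and independent of $\Lambda$. Otherwise it is zero.

\item If $m_0^2=256/105$, the monomial $(a_1^*)^2a_{-2}^*a_0^4$ is resonant. Its
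coefficient in $Z_5(m_0)$ is nonzero and independent of $\Lambda$.
\end{enumerate}
\end{lemma}

We write $B_{n'n}$ for the matrix of $B$ in the basis indexed by labels. If
$p=0$ and $R=\pm1$, then $B_{n'n}$ is a positive multiple of
\begin{equation}\label{eq:Bsym}
\langle n'|B|n\rangle\pm\langle-n'|B|n\rangle .
\end{equation}
Call $m>0$ \emph{generic} if different blocks have different energies at $m$,
and none of the differences in (a) vanishes at $m$. All but countably many $m$
are generic.

\subsection{From labels to eigenvalues}
A \emph{cluster} at $m_0>0$ is the finite set $\cN$ of all labels with a given
energy $E_n(m_0)=E_*$.

\begin{proposition}\label{prop:labels}
For each cluster there are discs $U\ni m_0$ and $G\ni E_*$ such that, for
$m\in U$ and all small $\eps$, the spectrum of $H(P_{m,\eps})$ in the
half-sector does not meet $\partial G$. For $m$ in a compact subset of
$U\setminus\{m_0\}$ and small $\eps$, the spectrum in $G$ consists of simple
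eigenvalues
\begin{equation}\label{eq:lambda}
\lambda_n=E_n(m)+\eps^2\Delta_n(m)+\sum_{r=3}^{10}\eps^r\lambda_{n,r}(m)
+O(\eps^{11}),\qquad n\in\cN .
\end{equation}
The coefficients are holomorphic in $U\setminus\{m_0\}$. They are the locally
uniform limits, as $\Lambda\to\infty$, of the (analytically continued)
coefficients of the formal eigenvalues of $Z$ on the span of $\cN$. If $m_0$ is
generic, it need not be removed from $U$.
\end{proposition}

\begin{proof}
Choose $G$ so that $E_*$ is the only energy of a label at $m_0$ in $\overline G$.

\emph{Step 1: counting.} Let $m=m_0$. Suppose that along a sequence $\eps\to0$
we have orthonormal eigenvectors $\Psi^1,\dots,\Psi^l$ in the half-sector, with
convergent eigenvalues. By Lemma~\ref{lem:stable} the expectations of
$-\partial_q^2$, $H'$ and $W(q)\ge\frac18m^2(|q|-1/\eps)^2$ in these vectors are
bounded. Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on
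$[\frac12,\infty)$. Translate the vectors $\sqrt2\chi(\eps q)\Psi^i$ so that
$q=1/\eps$ goes to the origin. They are bounded in the form domain of
$-\partial_q^2+q^2+H'$, so a subsequence converges in $\cF$. The limits are
orthonormal, because the $\Psi^i$ have the same $J$-parity and their mass in
$|\eps q|\le\frac12$ tends to zero. Testing against vectors of $\cD$ with compact
support in $q$ shows that the limits are eigenvectors of $H_m$ in the sector,
with the limiting eigenvalues.

So for small $\eps$ there are at most $\#\cN$ eigenvalues near $\overline G$, and
they tend to $E_*$. By Lemma~\ref{lem:stable}, passing from $m_0$ to a complex
$m$ is a perturbation with relative form bound $O(|m-m_0|)$, uniformly in
$\eps$. Hence on a small disc $U$ the resolvent is uniformly bounded on
$\partial G$, and the Riesz projection $\Pi$ has rank at most $\#\cN$.

\emph{Step 2: approximate eigenvectors.} The difference $H_m-H_{m_0}$ is
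$O(|m-m_0|)$ as an operator from $\cH_{j+1}$ to $\cH_j$. So after shrinking $U$,
the resolvent of $H_m$ in the sector is bounded and holomorphic from $\cH_j$ to
$\cH_j\cap D(H_{m_0})$, for spectral parameter on $\partial G$ and $j\le30$. Let
$\Pi_0$ be its Riesz projection. The explicit Bogoliubov transformation shows
that the Fock states are holomorphic in $m$ with values in these spaces. Those
indexed by $\cN$ define a map $\Phi_0\colon\C^{\cN}\to\cF$ with
$H_m\Phi_0=\Phi_0A_0$, where $A_0=\operatorname{diag}E_n(m)$.

For $1\le r\le10$ put
$F_r=\sum_{0<i<r}\Phi_iA_{r-i}-V_1\Phi_{r-1}-V_2\Phi_{r-2}$, with $\Phi_{-1}=0$,
and define the matrix $A_r$ and the map $\Phi_r$ by
\[
\Phi_0A_r=-\Pi_0F_r,\qquad
\Phi_r=\frac1{2\pi i}\oint_{\partial G}(H_m-z)^{-1}(1-\Pi_0)F_r(z-A_0)^{-1}dz .
\]
Then $\Phi=\sum\eps^r\Phi_r$ and $A=\sum\eps^rA_r$ are holomorphic in $U$. They
are the unique solution, to this order, of
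\begin{equation}\label{eq:bloch}
K\Phi=\Phi A+O(\eps^{11}),\qquad\Pi_0\Phi=\Phi_0 .
\end{equation}
Translate $\Phi$ back to the well at $1/\eps$ and put $\tilde\Phi=(1\pm J)\Phi$,
with the sign of the half-sector. The overlap of $\Phi$ and $J\Phi$ tends to
zero, so $\tilde\Phi$ is uniformly injective. It satisfies the first equation in
\eqref{eq:bloch}, with $H(P_{m,\eps})$ for $K$. The resolvent bound of Step 1
gives $\Pi\tilde\Phi=\tilde\Phi+O(\eps^{11})$. So $\Pi\tilde\Phi$ is a basis of
the range of $\Pi$, in which $H(P_{m,\eps})$ has the matrix $A+O(\eps^{11})$.

\emph{Step 3: the matrix.} The same recursion for $K^\Lambda$ gives matrices
$A_r^\Lambda$. By Lemma~\ref{lem:standard}(III) they tend to $A_r$ uniformly on
$U$. For real $m$ near $m_0$, the span of $\cN$ is invariant under $Z$, and
uniqueness in \eqref{eq:bloch} gives $A^\Lambda=TZT^{-1}$ to order ten, where
$T=\Phi_0^{-1}\Pi_0e^S\Phi_0$. Since $S_1$ is non-resonant, $T=1+O(\eps^2)$. So
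$A_1^\Lambda=0$, and $A_2^\Lambda$ differs from $Z_2$ by a commutator with
$A_0$. Therefore $A_1=0$, and the restriction of $A_2$ to a block is diagonal,
with entries $\Delta_n=\lim\Delta_n^\Lambda$.

Shrink $U$ so that in $U\setminus\{m_0\}$ different blocks have different $E_n$,
and labels in one block have different $\Delta_n$. There we can separate the
blocks of $A+O(\eps^{11})$ by a similarity. Each of them takes the form
$E_n+\eps^2(\operatorname{diag}\Delta+O(\eps))$, and the perturbation theory of
simple eigenvalues gives \eqref{eq:lambda}. Each coefficient is a polynomial in
the entries of the $A_r$ and in the inverses of the nonzero differences just
mentioned. This proves the statement about limits. If $m_0$ is generic, there is
only one block, and the argument applies at $m_0$ too.
\end{proof}

By Lemma~\ref{lem:comp}(b), for $m$ in a connected compact subset of
$U\setminus\{m_0\}$ and small $\eps$, the points $(P_{m,\eps},\lambda_n)$ lie on
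a single component. The eigenvalue $\lambda_n$ is determined by the first two
terms of \eqref{eq:lambda}, and the discs $U$ cover the positive axis. So this
component depends only on $n$. We denote it by $\cC_n$, and say that $n$ is
\emph{a label of} $\cC_n$.

\subsection{Every component has infinitely many labels}
So far nothing prevents all the eigenvalues on a component from escaping to
infinity as $\eps\to0$. To exclude this we approach the double well through
complex couplings. For $s=|s|e^{i\theta}$, $0<\gamma\le1$ and $b\in\C$, put
\[
Q=s^3\gamma\,(\phi^2-b/s)^2,\qquad h=-\tfrac12\partial_y^2+\gamma(y^2-b)^2 .
\]
The next lemma compares $H(Q)$ with $H'+sh$ for small $s$.

\begin{lemma}\label{lem:zero}
There is $\theta_0\in(0,\pi/6)$ with the following property. For each $L>0$
there is $C$ such that, if $0\le\theta\le\theta_0$, $0<|s|\le1/C$,
$\operatorname{dist}(b,[0,1/\gamma])\le L$, and $E$ is an eigenvalue of $H(Q)$
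with $|E|\le L$, then
\[
\bigl\|(h-(E-j)/s)^{-1}\bigr\|\ge|s|^{-1/2}/C
\]
for some integer $j\in[0,C]$. The norm is read as infinite on the spectrum
of $h$.
\end{lemma}

\begin{proof}
In the expression \eqref{eq:terms} for $H(Q)$, replace $q$ by $e^tq$ and
$\partial_q$ by $e^{-t}\partial_q$. Let $|t|<\theta_0$. The result consists of
the terms of $H(|s|^3\gamma\phi^4)$, multiplied by factors $1+O(\theta_0)$, and
of multiples of $q^2$, $\Xi_2$ and $1$, which have relative form bound zero. By
Lemma~\ref{lem:stable} with $w=0$, this is a holomorphic family of type (B) in
$t$, provided that $\theta_0$ is a sufficiently small absolute constant. For
real $t$ its members are unitarily equivalent. So $E$ is an eigenvalue for all
$t$. Taking $t=-i\theta/2$ and $q=|s|^{-1/2}y$, we find that $E$ is an
eigenvalue of
\[
\tilde H=H'+sh+s^2\gamma(6y^2-2b)\Xi_2+4s^{5/2}\gamma y\,\Xi_3+s^3\gamma\,\Xi_4 .
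\]

Write $b=b_1+b_2$ with $0\le b_1\le1/\gamma$ and $|b_2|\le L$. Apply
Lemma~\ref{lem:stable} with $g=|s|^3\gamma$, $w=b_1/|s|$ and $A=1$, so that
$W(q)=|s|\gamma(y^2-b_1)^2$. The terms of $\tilde H$ that contain $b_2$ are
bounded by $C|s|^{1/2}(W(q)+H'+1)$. The others are the $T_i$ multiplied by
$1+O(\theta_0)$. Hence $\re\tilde H\ge\frac12H(W)-C$, with $\theta_0$ independent
of $L$. A normalized eigenvector $\Psi$ therefore satisfies
$\langle\Psi,(H'+W(q))\Psi\rangle\le C$, and in particular
$\|\gamma y^2\Psi\|\le C|s|^{-1/2}$.

The bound on $H'$ gives a Fock basis vector of $\cF'$, of energy $j\le C$, along
which the component $u(y)$ of $\Psi$ has norm at least $c$. This basis vector is
in the domain of each $\Xi_r$. So the corresponding component of the equation
$\tilde H\Psi=E\Psi$ reads $\|(j+sh-E)u\|\le C|s|^{3/2}$.
\end{proof}

We need three facts about $h$. For real $b$, denote its eigenvalues by
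$\nu_0<\nu_1<\cdots$.
\begin{itemize}
\item For $\gamma=1$ and $b=0$, the gaps $\nu_{i+1}-\nu_i$ tend to infinity, by
the Bohr--Sommerfeld formula \cite{Ti}.
\item For $b=1/(8\gamma)$ and $\gamma\to0$, both $\nu_{2r}$ and $\nu_{2r+1}$ tend
to $r+\frac12$, by the harmonic approximation \cite{Si83}.
\item For $\gamma=1$, the set of pairs $(b,\nu)\in\C^2$ such that $\nu$ is an
eigenvalue has exactly two irreducible components, one for even and one for odd
eigenfunctions. This is the theorem of Eremenko and Gabrielov \cite{EG}.
\end{itemize}

\begin{proposition}\label{prop:infinite}
Every component $\cC$ has infinitely many labels.
\end{proposition}

\begin{proof}
We say that $\cC$ \emph{meets} a set if $\cC(Q)$ does, and we use
Lemma~\ref{lem:comp}(a) throughout.

\emph{Step 1: rotating $s$.} Let $0\le b\le1/\gamma$. Suppose that the
eigenvalues of $h$ below $|s|^{-2}$ lie within $|s|^{1/2}$ of a fixed set
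$Y\subset[0,\infty)$ whose gaps are bounded below. Since $h$ is self-adjoint,
Lemma~\ref{lem:zero} puts the eigenvalues $|E|\le L$ in discs $D_{j,\nu}$ of
radius $C|s|^{3/2}$ with centres $j+s\nu$, where $0\le j\le C$, $\nu\in Y$ and
$|s|\nu\le C$.

Keep $|s|$ small and fixed. For $0\le\theta\le|s|^{5/4}$ these discs lie in a
fixed union of discs of radius $C|s|^{5/4}$ about the points $j+|s|\nu$. Points
with the same $j$ are $c|s|$ apart, and $j$ takes boundedly many values. So the
connected components of the union have diameter $O(|s|^{5/4})$. For
$|s|^{5/4}\le\theta\le\theta_0$ the discs $D_{j,\nu}$ are disjoint, because the
rays $j+s\R_+$ are at least $\sin\theta$ apart. So, as long as the points
concerned lie in $|E|\le L-1$, we have two implications. If $\cC$ has a point $E$
at $\theta=0$, then at $\theta=\theta_0$ it meets a disc $D_{j,\nu}$ with
\begin{equation}\label{eq:rotate}
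E=j+|s|\nu+O(|s|^{5/4}).
\end{equation}
Conversely, if $\cC$ meets $D_{j,\nu}$ at $\theta=\theta_0$, then at $\theta=0$ it
has a point $E$ that satisfies \eqref{eq:rotate}.

\emph{Step 2: the start.} Take $\gamma=1$ and $b=0$, so that $Q=s^3\phi^4$, and
let $Y$ be the spectrum of $h$. By Lemma~\ref{lem:comp}(d), $\cC$ has a point
that stays bounded as $s\downarrow0$. By Step 1, $\cC$ meets some disc
$D_{j,\nu_i}$ at $\theta=\theta_0$, for one small value of $|s|$. The discs stay
disjoint as $|s|$ decreases. So $\cC$ meets $D_{j,\nu_i}$ for all smaller $|s|$,
with the same $j$ and $i$.

\emph{Step 3: deforming $h$.} Fix an integer $r\ge0$. By \cite{EG} there is a
path from $b=0$ to $b=\frac18$, with $\gamma=1$, along which $\nu_i$ continues
through simple eigenvalues to $\nu_{2r}$ or $\nu_{2r+1}$. Let $\Gamma$ be a small
circle that moves with this eigenvalue. Continue the path by $b=1/(8\gamma)$,
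$\gamma\downarrow0$. On this part let $\Gamma$ be a moving circle which encloses
$\nu_{2r}$ and $\nu_{2r+1}$ and stays a fixed distance away from the spectrum.
On the whole path the circles are bounded, and the resolvent of $h$ is bounded
on them.

Keep $\theta=\theta_0$, and enlarge $L$ to cover the path. We claim that for
small $|s|$ the circle $j+s\Gamma$ is free of the spectrum of $H(Q)$ along the
whole path. By Lemma~\ref{lem:zero} it is enough to bound the resolvent of $h$
at the points $\nu+(j-j')/s$, where $\nu\in\Gamma$ and $j'$ is an integer. For
$j'=j$ this has been done. For $j'\neq j$ the point is far from the numerical
range of $h$, which lies in a fixed region $|\im z|\le C(1+|\re z|)^{1/2}$. This
proves the claim. So $\cC$ meets the interior of $j+s\Gamma$ along the whole
path.

\emph{Step 4: the end.} Fix a small generic $m$ and let $|s|=m$. For all small
$\gamma$, Step 1 applies with $Y=\{\frac12,\frac32,\dots\}$, and $\cC$ meets
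$D_{j,r+1/2}$. Rotate back to $s=m$. Then $Q=P_{m,\eps}+e(m)$ with
$\eps^2=8\gamma m$, and $e(m)=m/2+O(m^4)$. So for all small $\eps$ the set
$\cC(P_{m,\eps})$ contains a point $j+rm+O(m^{5/4})$. By
Proposition~\ref{prop:labels}, $\cC$ has a label $n$ with
\[
E_n(m)=j+rm+O(m^{5/4}).
\]
Suppose that $\cC$ has finitely many labels. Then one of them satisfies this
relation for a sequence $m\to0$. Since $E_n(m)=\sum|k|n_k+n_0m+O(m^2)$, it has
$n_0=r$. As $r$ was arbitrary, this is a contradiction.
\end{proof}

\section{Moves on labels}\label{sec:moves}

\subsection{The sum rule}

\begin{lemma}\label{lem:sum}
Let $\cN$ be a cluster at $m_0$, and let $\cC$ be a component. For
$3\le r\le10$,
\[
\sum_{n\in\cN,\ \cC_n=\cC}\Res_{m_0}\lambda_{n,r}=0 .
\]
\end{lemma}

\begin{proof}
For small $\eps$, the sum of the roots of the polynomial in
Lemma~\ref{lem:comp}(a) is holomorphic in $m\in U$. On a fixed circle about
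$m_0$ it equals the sum of those $\lambda_n$ for which $\cC_n=\cC$. Integrate
over this circle and insert \eqref{eq:lambda}.
\end{proof}

Call $n\in\cN$ \emph{regular} if $\Delta_n(m_0)\ne\Delta_{n'}(m_0)$ for all other
labels $n'$ in its block, and $E_n'(m_0)\ne E'_{n'}(m_0)$ for all $n'\in\cN$ with
$|n'|=|n|\pm1$.

\begin{lemma}\label{lem:residue}
If $n$ is regular, then
\begin{equation}\label{eq:residue}
\Res_{m_0}\lambda_{n,6}=\sum_{n'\in\cN,\ |n'|=|n|\pm1}
\frac{|B_{n'n}|^2}{E_n'(m_0)-E'_{n'}(m_0)} .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:labels} it suffices to prove this for the formal
eigenvalues of $Z$, with $\Lambda$ large. Off the diagonal, $Z=O(\eps^3)$. So
separating the block of $n$ from the others changes its matrix by $O(\eps^6)$,
and changes its $nn$ entry by
\[
\eps^6\sum_{n'}\frac{(Z_3)_{nn'}(Z_3)_{n'n}}{E_n-E_{n'}}+O(\eps^7),
\]
where $n'$ runs over the other blocks. The eigenvalue changes by the same
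expression. Before the change, its coefficients are holomorphic at $m_0$, by the
first condition of regularity. The resonant monomials in $Z_3$ change the number
of particles by one (see the Appendix). The second condition now gives
\eqref{eq:residue}.
\end{proof}

We call \eqref{eq:residue} the \emph{residue of $n$}.

\subsection{Reduction lemmas}
Call a label \emph{reducible} if it has at least three particles and its momenta
are not all equal. In the antisymmetric sector we require at least four
particles.

\begin{lemma}\label{lem:descent}
If $n$ is reducible, $\cC_n$ has infinitely many labels with fewer than $|n|$
particles.
\end{lemma}

\begin{proof}
Choose a triple $l=\{l_1,l_2,l_3\}\subset n$ of momenta which are not all equal,
and let $t$ be its sum. In the antisymmetric sector we also require $t\ne0$.
This can be arranged with a positive momentum, a negative momentum and a third
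one. Indeed, if every choice of the third gave $t=0$, then, since $|n|\ge4$ and
$p=0$, all the remaining momenta would vanish and we would have $n=-n$.

For a large integer $k$, let $n^k$ arise from $n$ by replacing $l$ with
$\{k,t-k\}$. Comparing $m=0$ with large $m$, we find $m_k>0$ at which
\[
\omega_{l_1}+\omega_{l_2}+\omega_{l_3}=\omega_k+\omega_{t-k},
\]
and $m_k\to\infty$ as $k\to\infty$. Let $\cN$ be the cluster of $n$ at $m_k$.

We have $B_{n^kn}\ne0$. Outside the antisymmetric sector this follows from
Lemma~\ref{lem:amplitudes}(b), since no cancellation can occur in
\eqref{eq:Bsym}. In the antisymmetric sector $n^k$ is a label because $t\neq0$,
and we claim that $\langle-n^k|B|n\rangle=0$. Otherwise
$-(n\setminus l)\subset n$. Then $l$ contains the multiset with multiplicities
$\max(n_i-n_{-i},0)$. This multiset is nonempty, has sum zero, and contains
neither $0$ nor two opposite numbers. So it has at least three elements and
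equals $l$, contrary to $t\ne0$.

At $m=m_k$ we have $E_n=|n|m+O(1/m)$. So for large $k$ no label in $\cN$ has more
than $|n|$ particles. Those with exactly $|n|$ particles have bounded momenta,
and hence belong to a finite list. A nonzero algebraic function has finitely
many zeros. So for large $k$ they all lie in the block of $n$ and, by
Lemma~\ref{lem:amplitudes}(a), have different values of $\Delta$. Their slope
$E_n'$ tends to $|n|$. By \eqref{eq:slope}, all other slopes in $\cN$ are at most
$|n|-1$. Thus the labels with $|n|$ particles are regular, their residues are
nonnegative, and the residue of $n$ is positive.

By Lemma~\ref{lem:sum}, $\cC_n$ has a label $n'\in\cN$ with $|n'|<|n|$. From
$E_{n'}(m_k)\ge|n|m_k$ we get $\sum|i|n'_i\ge m_k$. So infinitely many such
labels arise as $k\to\infty$.
\end{proof}

Three particles with equal momenta do not couple to two particles at this order.
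States of particles at rest therefore need another move.

\begin{lemma}\label{lem:rest}
Let $p=0$, $R=1$ and $m_0^2=256/105$. Let $n$ consist of $M\ge4$ zeros. Then
$\cC_n$ has a label $n'\ne n$ with $E_{n'}(m_0)=Mm_0$.
\end{lemma}

\begin{proof}
Let $\cN$ be the cluster of $n$. Its other labels have fewer than $M$ particles,
and hence slopes less than $E_n'=M$.

A resonant monomial of degree at most six which takes $|n\rangle$ to another
Fock state must replace three or four zeros by a pair $\{k,-k\}$. This requires
$k^2=\frac54m_0^2$ or $k^2=3m_0^2$, and neither number is an integer. So the
off-diagonal entries of $Z$ in row and column $n$ are $O(\eps^5)$. The formal
eigenvalue is therefore
\[
Z_{nn}+\eps^{10}\sum_{n'\ne n}\frac{(Z_5)_{nn'}(Z_5)_{n'n}}{E_n-E_{n'}}
+O(\eps^{11}).
\]
Every term of the sum has a nonnegative residue at $m_0$. By
Lemma~\ref{lem:amplitudes}(c), the term in which four zeros are replaced by
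$\{1,1,-2\}$ has a positive residue, independent of $\Lambda$. So
$\Res_{m_0}\lambda_{n,10}>0$, and Lemma~\ref{lem:sum} applies.
\end{proof}

The last two lemmas concern the antisymmetric sector. There every label has at
least three particles. The labels with exactly three are $\{a,b,-a-b\}$ with
$1\le a\le b$, and each of them forms a block by itself.

\begin{lemma}\label{lem:four}
In the antisymmetric sector, all labels with four particles belong to one
component.
\end{lemma}

\begin{proof}
Let $|n|=4$. Let $u\ne0$ be a momentum of $n$ such that the other three are not
all equal. As we saw in the proof of Lemma~\ref{lem:descent}, such a $u$ exists.
Follow that proof with $l=n\setminus\{u\}$. All labels in $\cN$ have three or
four particles and are regular. By Lemma~\ref{lem:sum}, $\cC_n$ has a label
$n'\in\cN$ with negative residue. It has three particles, and $B$ couples it to
the block of $n$. So one of its momenta, say $v$, is bounded as $k\to\infty$.

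Write $n'=\{v,\ \kappa-v/2,\ -\kappa-v/2\}$, where $2\kappa$ is a nonnegative
integer. At $m=m_k$,
\[
E_{n'}=m+2\omega_\kappa+v^2\Bigl(\frac1{2m}+\frac{m^2}{4\omega_\kappa^3}\Bigr)
+O(m^{-3}).
\]
Since $E_{n'}=E_n=4m+O(1/m)$, we get $\kappa=\sqrt5\,m/2+O(1/m)$. For large $k$
this determines $\kappa$, and then the energy determines $v^2$. The same applies
to $n^k$. Hence $n'=n^k$ as labels.

So $\cC_n$ contains the labels $\{|u|,k,-|u|-k\}$ for all large $k$, and
therefore depends only on $|u|$. The label $\{|u|,1,0,-|u|-1\}$ admits both $|u|$
and $1$ as its distinguished momentum. So the component is the same for all $u$.
\end{proof}

\begin{lemma}\label{lem:three}
In the antisymmetric sector, let $n=\{a,b,-a-b\}$ with $1\le a\le b$. If $b$ is
large enough, $\cC_n$ has a label with four particles.
\end{lemma}

\begin{proof}
Choose $u\in\{1,2\}$ with $a+u\ne b$, and put $n'=\{a,u,0,-a-u\}$. Comparing
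$m=0$ with large $m$, we find $m$ at which
$\omega_b+\omega_{a+b}=\omega_u+m+\omega_{a+u}$, that is, $E_n=E_{n'}$. This
equation gives $3m\ge2b-4$. It also gives $\omega_{2a}\le2m+4$, and hence
$\omega_a\le\sqrt7\,m/2+O(1)$. So for large $b$,
\[
E_{n'}\le(2+\sqrt7)m+O(1)<5m .
\]
Thus the labels in the cluster of $n$ have three or four particles. By
\eqref{eq:slope}, the former have slopes at most $3$ and the latter at least
$16/5$. So the labels with three particles are regular and have nonpositive
residues. The multisets $n$ and $-n'$ are disjoint, so $B_{n'n}\ne0$ by
\eqref{eq:Bsym}, and the residue of $n$ is negative. Now apply
Lemma~\ref{lem:sum}.
\end{proof}

\section{Irreducibility and connectivity of the spectral locus}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\cC$ be a component. It has infinitely many labels, by
Proposition~\ref{prop:infinite}.

Consider first the antisymmetric sector. There every label with more than three
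particles is reducible. By repeated use of Lemma~\ref{lem:descent}, $\cC$ has
infinitely many labels with three particles. By Lemma~\ref{lem:three} it has a
label with four. By Lemma~\ref{lem:four} there is only one such component.

Now consider any other sector. Fix a reducible label $n$ with three particles,
and put $\cC_*=\cC_n$. The proof of Lemma~\ref{lem:descent} gives, for all large
$k$, a label of $\cC_*$ with at most two particles and with energy
$E_n(m_k)\ge3m_k$. It must have exactly two particles. Since $\omega_k$ is
strictly convex in $k$, it is $\{k,p-k\}$. So all but finitely many labels with
two particles belong to $\cC_*$. It remains to show that $\cC$ has infinitely
many labels with two particles.

Suppose that $\cC$ has a reducible label. Only finitely many labels with a given
number of particles, other than two, fail to be reducible. So repeated use of
Lemma~\ref{lem:descent} ends with infinitely many labels with two particles.

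Suppose that $\cC$ has no reducible label and only finitely many labels with two
particles. Then it has infinitely many labels whose momenta are all equal. So
$p=0$, and these momenta are zero. By Lemma~\ref{lem:rest}, $\cC$ has labels of
arbitrarily large energy whose momenta are not all equal. Each of them is
reducible or has two particles, which is a contradiction.

So the spectral locus is irreducible. It contains simple eigenvalues, by
Proposition~\ref{prop:labels}. Hence the multiple eigenvalues form a proper
analytic subset. Its complement is connected and projects locally
biholomorphically to the space of couplings. This gives the analytic
continuation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The reflection $R$ exchanges the momenta $p$ and $-p$, so it is enough to
consider half-sectors with $p\ge0$. We claim that their spectral loci are
different. By Lemma~\ref{lem:norm}, the lowest eigenvalue of
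$H(\frac12m^2\phi^2+g\phi^4)-e(m)$ in a half-sector tends to that of $H_m$ as
$g\downarrow0$. In this limit $J|n\rangle=(-1)^{|n|}|n\rangle$. The lowest states
of the two half-sectors are given by the following multisets:
\[
\begin{array}{lll}
p>0: & \{p\}, & \{\lfloor p/2\rfloor,\lceil p/2\rceil\};\\
p=0,\ R=1: & \emptyset, & \{0\};\\
p=0,\ R=-1:\quad & \{1,1,-2\},\quad & \{1,1,0,-2\}.
\end{array}
\]
Their energies are pairwise different functions of $m$, which proves the claim.

The loci are irreducible hypersurfaces. So their pairwise intersections have
codimension at least two, and so do their sets of multiple eigenvalues. These
sets project into a countable union of local complex hypersurfaces in the
$(a,g)$ plane. The real points of this union form a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
The case of $\cP_4^{\rm ev}$ is Theorem~\ref{thm:one}.

Consider a sector over $\cP_4$. By the previous proof, the generic points of the
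loci of its two half-sectors are simple eigenvalues in the sector. By
Lemma~\ref{lem:comp}(b) they lie on components $\cC_+$ and $\cC_-$. There are no
other components, by Lemma~\ref{lem:comp}(c) applied to a real even polynomial
with simple spectrum. Suppose that $\cC_+\neq\cC_-$.

By Theorem~\ref{thm:two} and Fubini's theorem, there are a generic $m$ and a
sequence $\eps\to0$ for which $H(P_{m,\eps})$ has simple spectrum in the sector.
The label of lowest energy forms a cluster by itself. The corresponding disc $G$
contains two eigenvalues $\lambda_+\ne\lambda_-$, one from each half-sector, and
$\lambda_+-\lambda_-\to0$. Let $\Psi_\pm$ be normalized eigenvectors. Step 1 in
the proof of Proposition~\ref{prop:labels} shows that $\|\eps q\Psi_+\|$ is
bounded and that $|\langle\Psi_-,\eps q\Psi_+\rangle|\to1$.

Add $\tau\eps\phi$ to the polynomial. This adds $\tau\eps q$ to the Hamiltonian.
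By Lemma~\ref{lem:stable}, $\eps q$ is relatively form bounded, uniformly in
$\eps$. So for $\tau$ in a fixed disc about $0$ there are exactly two eigenvalues
in $G$ and none on $\partial G$. By Lemma~\ref{lem:comp}(a), each of $\cC_\pm$
accounts for one of them. So $\lambda_+(\tau)$ is holomorphic and uniformly
bounded in that disc. But second order perturbation theory gives
\[
\tfrac12\lambda_+''(0)=
\frac{|\langle\Psi_-,\eps q\Psi_+\rangle|^2}{\lambda_+-\lambda_-}+O(1),
\]
which is unbounded. This contradicts Cauchy's inequality, and settles the case
$d=4$.

Now let $d>4$, in either the even or the general family, and let $\cC,\cC'$ be
components. Choose a real quartic $P$ with simple spectrum in the subspace
considered (an even one in the even case). By Lemmas \ref{lem:comp}(d) and
\ref{lem:norm}, some points of $\cC(P+t\phi^d)$ and of $\cC'(P+t\phi^d)$ tend,
along sequences $t\downarrow0$, to eigenvalues $E$ and $E'$ of $H(P)$. Join
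$(P,E)$ to $(P,E')$ by a path of simple eigenvalues in the quartic locus. By
Lemma~\ref{lem:norm} this path persists, and depends continuously on $t$, when
$t\phi^d$ is added with $0<t\le t_0$. We obtain a connected set of simple
eigenvalues that meets both $\cC$ and $\cC'$. Hence $\cC=\cC'$.
\end{proof}

\section{Appendix}

Here we prove Lemma~\ref{lem:amplitudes}.

\subsection{Resonant monomials and trees}
For $\bk=(\omega,k)$ put $\bk^2=\omega^2-k^2$, and say that $\bk$ is \emph{on
shell} if $\bk^2=m^2$. For $\bk=(\omega_k,k)$ put
$\zeta_{\bk}=a_k/\sqrt{2\omega_k}$ and $\zeta_{-\bk}=a_k^*/\sqrt{2\omega_k}$. Then
$\phi=\sum\zeta_{\bk}e^{ikx}$, summed over all $\bk$ on shell with $k\in\Z$. The
monomial $\zeta_{\bk_1}\cdots\zeta_{\bk_r}$ is resonant when $\sum\bk_i=0$ at
$m=m_0$. Write $\bk_i=\frac m2(x_i+x_i^{-1},\,x_i-x_i^{-1})$ with real
$x_i\neq0$. The condition becomes
\begin{equation}\label{eq:cone}
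\sum x_i=\sum x_i^{-1}=0 .
\end{equation}
It cannot hold for $r=1$. For $r=3$ it implies $\sum x_i^2=0$, so it cannot hold
either. For $r=2$ and $r=4$ it says that $\prod(t-x_i)$ is an even polynomial,
so the $\bk_i$ come in opposite pairs. For $r=5$, there must be at least two
$x_i$ of each sign. Hence $Z_1=0$, the operator $Z_2$ is diagonal and independent
of $m_0$, and every monomial of $Z_3$ replaces three particles by two, or two by
three.

Write the part of $Z_{r-2}(m_0)$ of degree $r$ as
$\frac1{r!}\sum z(\bk_1,\dots,\bk_r)\wick{\zeta_{\bk_1}\cdots\zeta_{\bk_r}}$, with
$z$ symmetric. Put $\bk_I=(\omega_I,k_I)=\sum_{i\in I}\bk_i$. The \emph{tree
amplitude} $\cM(\bk_1,\dots,\bk_r)$ is a sum over the trees with leaves
$1,\dots,r$ and inner vertices of degree three or four. Each inner vertex
contributes the factor $3m^2$. Each inner edge contributes the factor
$1/(\bk_I^2-m^2)$, where $I$ is the set of leaves on one side of it. The
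following is a version of the familiar relation between normal forms and tree
diagrams.

\begin{lemma}\label{lem:tree}
Let $r\ge4$ and $m=m_0$. Suppose that $\sum\bk_i=0$, and that no $\bk_I$ with
$2\le|I|\le r-2$ is on shell. Then $z=\cM$ for large $\Lambda$.
\end{lemma}

\begin{proof}
In top degree, commutators are Poisson brackets. So the top-degree part of
\eqref{eq:normal}, with $\eps=1$, is a formal canonical transformation tangent
to the identity. It takes the field equation
\begin{equation}\label{eq:field}
(\partial_t^2-\partial_x^2+m^2)\phi
=-3m^2\bigl(\tfrac12\phi^2+\tfrac16\phi^3\bigr),
\end{equation}
projected to the modes $|k|\le\Lambda$, to the system
\[
\dot\zeta_{\bk}=-i\omega\zeta_{\bk}-\frac i{2\omega}\sum_j\frac1{j!}
\sum z(\bk'_1,\dots,\bk'_j,-\bk)\,\zeta_{\bk'_1}\cdots\zeta_{\bk'_j}.
\]
Take commuting variables $\eta_1,\dots,\eta_{r-1}$ with $\eta_i^2=0$, and put
$\eta_I=\prod_{i\in I}\eta_i$ and $I_*=\{1,\dots,r-1\}$. Solve the system with
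$\zeta_{\bk}(0)=\sum_{\bk_i=\bk}\eta_i$. Only resonant monomials occur, so
$\eta_I$ can appear in $\zeta_{\bk}$ only if $\bk_I=\bk$. By the hypothesis, the
only term of the solution which is nonlinear in $\eta$ occurs for
$\bk=\bk_{I_*}$, and equals $-\frac{iz}{2\omega}te^{-i\omega t}\eta_{I_*}$.
Transforming back, we get a solution of \eqref{eq:field} of the form
\[
\phi=\sum_I\phi_I\eta_Ie^{ik_Ix-i\omega_It}
-\frac{izt}{2\omega_{I_*}}\,\eta_{I_*}e^{ik_{I_*}x-i\omega_{I_*}t},
\qquad\phi_{\{i\}}=1 .
\]
Let $f_I$ be $3m^2$ times the sum of $\prod\phi_{I_j}$ over the partitions of
$I$ into two or three parts $I_j$. Equation \eqref{eq:field} gives
$\phi_I=f_I/(\bk_I^2-m^2)$ for $2\le|I|\le r-2$, and $z=f_{I_*}$. This recursion
generates the sum over trees, as in \cite{BG}.
\end{proof}

For $r=4$ and $r=5$ the hypothesis on the $\bk_I$ always holds, because
\eqref{eq:cone} has no solution with three variables.

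\subsection{Four leaves}
Put $\mu=m^2$ and $\pi_{kl}=\omega_k\omega_l-kl$. The amplitude with the leaves
$\pm(\omega_k,k)$ and $\pm(\omega_l,l)$ is
\[
\cM_{k,l}=3\mu+9\mu^2\Bigl(-\frac1\mu+\frac1{\mu+2\pi_{kl}}
+\frac1{\mu-2\pi_{kl}}\Bigr).
\]
The terms of $Z_2$ of degree less than four commute with $R$, so they are
constant on a block. Up to these terms,
\[
\Delta_n^\Lambda=\sum_{k<l}\frac{\cM_{k,l}}{4\omega_k\omega_l}n_kn_l
+\sum_k\frac{\cM_{k,k}}{16\omega_k^2}n_k(n_k-1).
\]
Put $d_k=n_k-n_{-k}$ for $k>0$. On a block, $\Delta_n^\Lambda$ is a constant plus
$\sum_{0<k\le l}\beta_{kl}d_kd_l$, where
\begin{align*}
\beta_{kl}&=\frac{\cM_{k,l}-\cM_{k,-l}}{8\omega_k\omega_l}\\
&=\frac{9\mu}2\Bigl(\frac1{3\mu+4(k^2+kl+l^2)}-\frac1{3\mu+4(k^2-kl+l^2)}\Bigr)
\qquad(k<l),\\
\beta_{kk}&=\frac{\cM_{k,k}-2\cM_{k,-k}}{32\omega_k^2}
=\frac{9\mu^2}{16(\mu+k^2)}\Bigl(\frac1{\mu+4k^2}-\frac1{3\mu+4k^2}\Bigr).
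\end{align*}
In both cases the leftmost pole of $\beta_{kl}$ is $\mu=-\frac43(k^2+kl+l^2)$.

Let $n,n'$ be different labels in one block. Then $d-d'\neq0$ and $d+d'\ne0$,
and $\Delta_n^\Lambda-\Delta_{n'}^\Lambda$ is the value of the associated
bilinear form on these two vectors. Let $k$ and $l$ be the largest indices in
their supports. Exactly one term has a pole at $-\frac43(k^2+kl+l^2)$. So the
difference is not zero, which proves (a).

\subsection{Five leaves}
Put $G_{ij}=m^2/((\bk_i+\bk_j)^2-m^2)=x_ix_j/(x_i^2+x_ix_j+x_j^2)$. Then
\[
\cM=9m^2F,\qquad F=\sum G_{ij}+3\sum G_{ij}G_{kl}.
\]
The first sum is over the $10$ pairs, and the second over the $15$ sets of two
disjoint pairs. By \eqref{eq:cone}, the $x_i$ are the roots of
$t^5+e_2t^3-e_3t^2-e_5$, where the $e_i$ are their elementary symmetric
functions. So $F$ is a rational function of $(e_2,e_3,e_5)\in\C^3$. We claim that
\begin{equation}\label{eq:five}
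F=\frac{e_2e_3-25e_5}{e_2e_3-e_5}.
\end{equation}

Put $\delta=e_5-e_2e_3$. Every root satisfies $(x_i^3-e_3)(x_i^2+e_2)=\delta$.
Suppose that $e_5\ne0$ and that the denominator of $G_{12}$ vanishes. Then
$x_1^3=x_2^3$ and $x_1^2\neq x_2^2$, so $\delta=0$. At a generic point of
$\delta=0$, the singular $G_{ij}$ are those formed from the three cube roots of
$e_3$. Their poles are simple, since
\[
x_i^3-x_j^3=\delta\bigl((x_i^2+e_2)^{-1}-(x_j^2+e_2)^{-1}\bigr),
\]
and no two of them are multiplied in $F$.

Near a generic point of $e_5=0$, two roots tend to zero, say $x_1$ and $x_2$,
with $x_1/x_2\to-1$. Then $G_{12}\to-1$ and $G_{34}+G_{35}+G_{45}\to-1$, while
the other $G_{ij}$ tend to zero. So $F\to1$. Therefore $\delta F$ is a
polynomial. It has weight five, so it is a combination of $e_2e_3$ and $e_5$.

One more value is needed. Take $x=(1,1,1,-y,-1/y)$ with $y+1/y=3$. Then
$e_2e_3=25$ and $e_5=1$, while $G_{12}=\frac13$, $G_{14}=G_{15}=-\frac12$ and
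$G_{45}=\frac18$. This gives $F=-\frac{15}8+3\cdot\frac58=0$, and
\eqref{eq:five} follows.

Now let $x_1,x_2,x_3>0>x_4,x_5$. Rescale the $x_i$ so that $x_4x_5=1$, and put
$\sigma=-x_4-x_5$. Then $\sum_{i\le3}x_i=\sum_{i\le3}x_i^{-1}=\sigma$. So
$\sigma\ge3$, with equality exactly when $x_1=x_2=x_3$. Both $\sum x_i^2$ and
$\sum x_i^{-2}$ are at least $\frac43\sigma^2-2\ge10$. Hence
\[
\frac{e_2e_3}{e_5}=\frac14\sum x_i^2\sum x_i^{-2}\ge25,
\]
with equality exactly when $x_1=x_2=x_3$. So $\cM=0$ if the three momenta are
equal, and $\cM>0$ otherwise. This proves (b).

\subsection{Seven leaves}
If $m^2=256/105$, then $\omega_1=\frac{19}{16}m$ and $\omega_2=\frac{13}8m$. So
$2\omega_1+\omega_2=4m$, and the monomial in (c) is resonant. Measure energies in
units of $m$. There are four leaves $(1,0)$, and three moving leaves with
$\omega=-\frac{19}{16},-\frac{19}{16},-\frac{13}8$. Up to passing to the
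complement, a set $I$ as in Lemma~\ref{lem:tree} consists of $j\ge2$ leaves at
rest, or of one moving leaf and $j\geq1$ leaves at rest. Accordingly $\bk_I^2-1$
equals $j^2-1$ or $j(j+2\omega)$. Neither vanishes, so the lemma applies.

Following \cite{Br,Vo}, we count the leaves at rest with an exponential
generating variable $w$, and put $D=w\partial_w$. Let $\psi=w+\cdots$ be the
series of the branches without a moving leaf. Let $F_\omega=1+\cdots$ be the
series of the branches with one moving leaf. The recursion in
Lemma~\ref{lem:tree} reads
\[
(D^2-1)\psi=\tfrac32\psi^2+\tfrac12\psi^3,\qquad
(D^2+2\omega D)F_\omega=(3\psi+\tfrac32\psi^2)F_\omega .
\]
Its solution is
\[
\psi=\frac w{1-w/2},\qquad
F_\omega=1+\frac{3\psi}{2\omega+1}+\frac{3\psi^2}{2(2\omega+1)(\omega+1)},
\]
as one checks using $D\psi=\psi+\frac12\psi^2$. In each tree, the paths between
the three moving leaves meet at one vertex, which contributes $3(1+\psi)$. So
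$\cM/m^2$ is $3\cdot4!$ times the coefficient of $w^4$ in
$(1+\psi)F_{-19/16}^2F_{-13/8}$. This product is $1/1815$ times
\begin{multline*}
(1+\psi)(11-24\psi+64\psi^2)^2(15-20\psi+16\psi^2)\\
=1815-8525\psi+31916\psi^2-51952\psi^3+60416\psi^4+\cdots .
\end{multline*}
The coefficients of $w^4$ in $\psi,\psi^2,\psi^3,\psi^4$ are
$\frac18,\frac34,\frac32,1$. The total is $42875/8=35^3/8$, which is not zero.
This proves (c), and completes the proof of Lemma~\ref{lem:amplitudes}.\qed

\end{document}
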